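\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\hgt}{ht}

\title{Invariant Measures of Sparse Multiplicative Semigroups\\ on the One-Dimensional Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Furstenberg's measure rigidity conjecture for every multiplicative semigroup of integers that has at least $\exp\exp((\log\log N)^{0.97})$ elements up to $N$: Lebesgue measure is its only non-atomic invariant probability measure on $\R/\Z$. This threshold is smaller than $\exp((\log N)^{\varepsilon})$ for every $\varepsilon>0$, whereas the theorem of Einsiedler and Fish requires $N^{\alpha}$ elements. Nothing is assumed about the entropy of the measure or the prime factors of the multipliers. It follows that averaging over such a semigroup splits any measure into an equidistributed part and a part near a bounded number of rational points.
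\end{abstract}

\section{Introduction}

A positive integer $a$ acts on $\T=\R/\Z$ by $T_a(x)=ax$. Furstenberg \cite{Fu} showed that a closed set invariant under two multiplicatively independent integers is finite or all of $\T$. He conjectured that Lebesgue measure is the only non-atomic probability measure with this invariance. Rudolph \cite{Ru} and Johnson \cite{Jo} proved the conjecture for ergodic measures of positive entropy. The case of zero entropy is open.

The entropy hypothesis can be exchanged for a larger semigroup. Einsiedler and Fish \cite{EF} proved rigidity for semigroups with $N^\alpha$ elements up to $N$. Kadyrov and Shynarbek showed that it suffices to have $N^\alpha$ integers up to $N$ whose ratios are ratios of elements of the semigroup (see \cite[\S1.2]{Ka}). Gilat \cite{Gi}, using the method of \cite{BFLM}, proved a finitary decomposition theorem for regular sets of $N^\alpha$ multipliers. Some much thinner semigroups of a special form, generated by $p$ and numbers $p^j+1$, were treated by Huang \cite{Hu}.

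Polynomial growth is the natural limit of the argument in \cite{EF}. Zero entropy only says that the measure lives on $N^{o(1)}$ intervals of length $1/N$, and the pigeonhole principle needs more multipliers than intervals. Here we go far below this limit.

The \emph{height} of a reduced fraction $u/v>0$ is $\hgt(u/v)=\max(u,v)$.

\begin{defn}
A multiplicative semigroup $\Sigma\subset\mathbb N$ is \emph{admissible} if, for all large $N$, its group of ratios $\Gamma=\{a/a':a,a'\in\Sigma\}$ has at least
\begin{equation}\label{growth}
\exp\exp\big((\log\log N)^{0.97}\big)
\end{equation}
elements of height at most $N$.
\end{defn}

In particular $\Sigma$ is admissible if $|\Sigma\cap[1,N]|$ is at least \eqref{growth} for all large $N$. For example, any multiplicatively independent integers $a_1,a_2,\dots$ with $\log a_r=O(r^{100})$ generate an admissible semigroup. Our main theorem is the following.

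\begin{thm}\label{main}
Let $\Sigma$ be admissible. Every $\Sigma$-invariant Borel probability measure on $\T$ is a convex combination of Lebesgue measure and a measure carried by $\Q/\Z$.
\end{thm}

For a finite set $S$ let $\nu_S*\mu=|S|^{-1}\sum_{a\in S}T_{a*}\mu$. Finite sets $S_j\subset\Sigma$ form a \emph{F\o lner sequence} if $|aS_j\triangle S_j|/|S_j|\to0$ for every $a\in\Sigma$. We obtain a decomposition of the kind studied in \cite{Gi}. It comes without a rate, but it applies to much sparser sets, and its exceptional points form a fixed finite set.

\begin{thm}\label{decomp}
Let $\Sigma$ be admissible, let $(S_j)$ be a F\o lner sequence, and let $\varepsilon>0$. There is $Q$ such that for every $\eta>0$, every $j\ge j_0(\eta)$ and every probability measure $\mu$ on $\T$, there are non-negative measures $\mu_1,\mu_2$ with $\nu_{S_j}*\mu=\mu_1+\mu_2$ and the following properties. We have $|\widehat{\mu_1}(n)|\le\varepsilon$ for $0<|n|\le1/\varepsilon$, and $\mu_2$ is supported within distance $\eta$ of the rationals of denominator at most $Q$.
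\end{thm}

Admissible semigroups have infinite rank, so the conjecture for $\times2,\times3$ is not settled here. We have not optimized the exponent $0.97$.

The proof shows that a measure with a non-zero Fourier coefficient lives on very few intervals. We lift it to the adelic solenoid and study the information carried by a box, which has one side for each place of $\Q$. When a box is extended towards a random product of $r$ multipliers, the new layer splits into nearly independent pieces at disjoint sets of places. If many pieces carried information, their sum would destroy the Fourier coefficient. The new information is therefore confined to places of very small total weight, and can be read from a much smaller box. This lets us multiply the logarithmic scale by $r^{1/20}$ while multiplying the information by only $r^{o(1)}$.

Several ideas come from earlier work. The final pigeonhole argument is that of \cite{EF}. The use of fibres of $T_a$ goes back to \cite{Ru,Ho}. The independence of the pieces is a finite analogue of the product structure of conditional measures in \cite{EK}. Section~\ref{S:non} uses the polytopes of exponents attached to rational approximations. These also appear in the work of Kadyrov \cite{Ka}, who proves uniform non-concentration at $0$ for five multipliers by Diophantine methods. We do not use the Rudolph--Johnson theorem or any sum-product estimate.

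\section{Preliminaries on adeles and random variables}

Write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance to the nearest integer. Let $\mathbb A$ be the adeles of $\Q$ and let $X=\mathbb A/\Q$, a compact group on which $\Q^*$ acts by automorphisms. The formula $\pi(y)=y_\infty-\sum_p\{y_p\}_p$, where $\{\cdot\}_p$ is the $p$-adic fractional part, defines a surjective homomorphism $X\to\T$.

For a finitely supported real vector $t=(t_v)$ indexed by the places, let
\[
B[t]=\{y\in\mathbb A:|y_v|_v\le e^{-t_v}\text{ for all }v\},
\]
and let $U[t]$ be its image in $X$. If $t_p=0$ for all primes $p$, then $U[t]=\{y:\|\pi(y)\|\le e^{-t_\infty}\}$. By the product formula,
\begin{equation}\label{prod}
y\in B[t],\quad y'\in B[t'],\quad y-y'\in\Q,\quad \sum_v\min(t_v,t'_v)>\log2\quad\Longrightarrow\quad y=y'.
\end{equation}

From now on $\Sigma$ is admissible.

\begin{lem}\label{gens}
The group $\Gamma$ contains multiplicatively independent elements $a_1,a_2,\dots$ of non-decreasing height with $\log\hgt(a_r)\le\exp((\log r)^{1.04})$ for large $r$.
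\end{lem}
\begin{proof}
The vector $(\log|a|_v)_v$ has $\ell^1$ norm $2\log\hgt(a)$, so these vectors are $2\log2$-separated. By comparison of volumes, a subgroup of rank at most $r$ has at most $(4\log N)^r$ elements of height at most $N$, for $N\ge3$. Thus $\Gamma$ has infinite rank. Let $a_r$ have least height among the elements independent of $a_1,\dots,a_{r-1}$. Comparing the bound with \eqref{growth} at $N=\hgt(a_r)-1$ gives $\log r\ge(1-o(1))(\log\log\hgt(a_r))^{0.97}$.
\end{proof}

We replace $\Gamma$ by the group generated by the $a_i$. Throughout, $r$ is large, implied constants do not depend on $r$, and
\[
L=\log r,\qquad E=\exp(2L^{1.04}).
\]
Thus $r=E^{o(1)}$ and $\log\hgt(a_r)\le\sqrt E$. For $n\in\Z^r$ write $a^n=\prod a_i^{n_i}$. Let $V$ consist of $\infty$ and the primes occurring in $a_1,\dots,a_r$. The maps $n\mapsto\log|a^n|_v$, for $v\in V$, extend to non-zero linear forms $\ell_v$ which span the dual of $\R^r$. We put them in the position found by Lewis \cite{Le}.

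\begin{lem}
There are a Euclidean structure on $\R^r$, unit vectors $\mathbf e_v$, and weights $\omega_v>0$ of sum $1$, such that $\ell_v(g)=\omega_v\langle\mathbf e_v,g\rangle$ and $\sum_v\omega_v\langle\mathbf e_v,g\rangle^2=|g|^2/r$.
\end{lem}
\begin{proof}
Minimize $\sum_v|A\ell_v|$ over $A\in\mathrm{SL}_r(\R)$, and write $A\ell_v=\omega_v\mathbf e_v$. The first variation shows that $\sum\omega_v\mathbf e_v\otimes\mathbf e_v$ is scalar. Rescale $A$ so that $\sum\omega_v=1$, and use the dual coordinates.
\end{proof}

A \emph{box} is a vector $\tau\in\R^V$. We set $B(\tau)=B[t]$ and $U(\tau)=U[t]$, where $t_v=\omega_v\tau_v$ on $V$ and $t_v=0$ elsewhere. The \emph{size} of $\tau$ is $\omega(\tau)=\sum\omega_v\tau_v$, and $\omega(A)=\omega(1_A)$ for $A\subset V$. A real number denotes a constant box. Inequalities, maxima $\vee$, minima $\wedge$, absolute values, and the non-negative parts $\tau_\pm=(\pm\tau)\vee0$ are taken coordinatewise.

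A vector $g\in\R^r$ defines the box $\hat g=(\langle\mathbf e_v,g\rangle)_v$. We have
\begin{equation}\label{hat}
\omega(\hat g)=0,\qquad \omega(|\hat g|)\le|g|/\sqrt r,\qquad y\in U(\tau+\hat n)\iff a^ny\in U(\tau)\quad(n\in\Z^r).
\end{equation}
A standard basis vector $\alpha$ of $\Z^r$ satisfies $|\alpha|^2/r\le|\alpha|\,\omega(|\hat\alpha|)$, so $|\alpha|\le2r\sqrt E$. For each $v\in V$, some such $\alpha$ has $|\ell_v(\alpha)|\ge\min(\log2,|\log a_1|)$. Consequently
\[
|V|\le E^{2/3},\qquad\omega_v\ge1/E,\qquad|\hat z|\le E\quad(z\in[-1,1]^r).
\]

Unless stated otherwise, $g,g',h$ are independent standard Gaussian vectors for this Euclidean structure. Each $\hat g_v$ is then a standard normal variable. We call $g$ \emph{tame} if $|\hat g|\le L$, which fails with probability at most $e^{-L^2/3}$. We use the Gaussian Poincar\'e inequality, by which a $C$-Lipschitz function of a standard Gaussian vector has variance at most $C^2$. We also use Nazarov's inequality \cite[Theorem 1]{CCK}: for every box $\tau$ and every $t>0$,
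\begin{equation}\label{naz}
\PP(\hat g\le\tau+t)-\PP(\hat g\le\tau)\le t\big(\sqrt{2\log|V|}+2\big)\le tL.
\end{equation}

The last lemma of this section says that a sum of many independent random phases is very unlikely to be biased.

\begin{lem}\label{sums}
Given $c,\eta\in(0,1/2)$, there are $k\ge2$ and $c'\in(0,1)$ such that the following holds for large $f$. Let $Z_1,\dots,Z_m,\zeta$ be independent discrete random variables, with $m\ge k$, and let $\phi_0(\zeta)$ and $\phi_l(\zeta,Z_l)$ take values in $\T$. For $l\le k$, suppose that some pairs of values of $Z_l$ are called neighbours, and that all other pairs satisfy
\[
\PP_\zeta\big(\|\phi_l(\zeta,z)-\phi_l(\zeta,z')\|\le\eta\big)\le c/8.
\]
Call a value \emph{rare} if its neighbours have total probability at most $e^{-f}$. Then
\[
\PP\Big(Z_1,\dots,Z_k\text{ are rare and }\operatorname{Re}\EE_\zeta\, e\big(\phi_0(\zeta)+\textstyle\sum_{l=1}^m\phi_l(\zeta,Z_l)\big)\ge3c\Big)\le e^{-c'f}.
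\]
\end{lem}
\begin{proof}
Choose $k$ with $(1-\eta^2)^{k/2}\le c/4$. By conditioning we may assume $m=k$. We may also assume that each $Z_l$ is rare with probability at least $e^{-f/2}$, and we condition on all of them being rare. The neighbours of any remaining value now have probability at most $e^{-f/2}$.

Put $q=\lceil100k/c\rceil$ and $n=\lfloor f/(8\log q)\rfloor$. Take independent copies $\zeta_1,\dots,\zeta_n$ of $\zeta$. At step $j$, reveal $\zeta_j$ and the values $\phi_l(\zeta_j,Z_l)$ rounded to multiples of $1/q$. Let $Y_j$ be $\operatorname{Re}e(\phi_0+\sum\phi_l)$ computed from these rounded values. Rounding changes it by at most $c/10$.

Except with probability $kq^ne^{-f/4}\le ke^{-f/8}$, the string revealed about each $Z_l$ has probability at least $e^{-f/4}$ given the $\zeta_j$, and then so do its initial segments. Consider a history with this property. Given the history, the $Z_l$ are independent, and two independent copies of $Z_l$ are neighbours with probability at most $e^{-f/4}\le c/8$. Hence, outside a set of $\zeta$ of probability $c/2$, their phases differ by more than $\eta$ with probability at least $1/2$. For such $\zeta$ we have $|\EE_{Z_l}e(\phi_l)|^2\le1-\eta^2$. H\"older's inequality gives $\EE_\zeta\prod_l|\EE_{Z_l}e(\phi_l)|\le3c/4$, so the next $Y_j$ has conditional mean at most $c$. By Azuma's inequality,
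\[
\PP\big(\textstyle\sum Y_j\ge2cn\big)\le e^{-c^2n/8}+ke^{-f/8}.
\]
On the other hand, given values of the $Z_l$ in the event of the lemma, the $Y_j$ are independent with mean at least $2.9c$. Then $\sum Y_j\ge2cn$ with probability at least $1/2$.
\end{proof}

\section{Non-concentration near rational points}\label{S:non}

Let $U^Q(\tau)$ be the set of $y\in X$ with $qy\in U(\tau)$ for some integer $1\le q\le Q$. Let $R(t,Q)$ be the set of $y\in X$ with $\|q\pi(y)\|\le e^{-t}$ for some such $q$. We show that a random multiple of any point is unlikely to be close to a rational unless it is extremely close. Integer parts of vectors are taken in the standard basis of $\Z^r$.

\begin{lem}\label{non}
Let $Q\le e^E$, $E^{15}\le\sigma\le e^{L^2}$, $y\in X$ and $z\in\R^r$. Then
\[
\PP\Big(a^{\lfloor z+\sigma g\rfloor}y\in R(E^5,Q)\setminus U^Q\big(\sigma/(2L^2)\big)\Big)\le2/L.
\]
\end{lem}
\begin{proof}
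We first show that for any $y,z$, any $\sigma$ with $b:=\sigma r^{-1/4}\ge4E^2$, and any $b'>0$,
\begin{equation}\label{step}
\PP\big(y\in U^Q(\hat z+\sigma\hat g+b)\setminus U^Q(\hat z+\sigma\hat g+b')\big)\le2r^{-1/4}+Lb'/\sigma.
\end{equation}
For each lift $\tilde y\in\mathbb A$ of $y$, let $K(\tilde y)$ be the set of $g$ with $q\tilde y\in B(\hat z+\sigma\hat g+b)$ for some $q\le Q$. Suppose that $g\in K(\tilde y)$ and $g'\in K(\tilde y')$, with witnesses $q,q'$ and with $\tilde y\ne\tilde y'$. Applying \eqref{prod} to $qq'\tilde y$ and $qq'\tilde y'$ gives
\[
b-\tfrac\sigma2\,\omega(|\hat g-\hat g'|)\le\log(2Q)\le b/2.
\]
By \eqref{hat}, $|g-g'|\ge r^{1/4}$. Of two sets at this distance, one has Gaussian measure at most $r^{-1/4}$, by Poincar\'e's inequality for the distance function. List the sets $K(\tilde y)$ by decreasing measure and group them by the parity of the index. We see that those after the first have total measure at most $2r^{-1/4}$.

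For the first set $K(\tilde y)$, fix one witness $q_0$. Since $|q_0/q|_v\le Q\le e^{\omega_vb}$ on $V$, every $g\in K(\tilde y)$ satisfies $q_0\tilde y\in B(\hat z+\sigma\hat g)$. This condition has the form $\sigma\hat g\le\tau$, where $\tau$ is fixed and may have infinite coordinates. If $\sigma\hat g\le\tau-b'$, then $y\in U^Q(\hat z+\sigma\hat g+b')$. So \eqref{naz} gives \eqref{step}.

Now put $\sigma_j=\sigma r^{-j/8}$ and $b_j=\sigma_jr^{-1/4}$, stopping at the first $j$ with $b_j\le E^3$. The vector $\sigma g$ has an independent summand distributed as $\sigma_jg$, and the other summand can be absorbed in $z$. Apply \eqref{step} at scale $\sigma_j$, with $b'=b_{j-1}$ for $j\ge1$ and $b'=\sigma/L^2$ for $j=0$. There are $O(L)$ steps, so
\begin{equation}\label{chain}
\PP\big(y\in U^Q(\hat z+\sigma\hat g+E^3)\setminus U^Q(\hat z+\sigma\hat g+\sigma/L^2)\big)\le1/L+O(L^2r^{-1/8})\le2/L.
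\end{equation}
Finally let $n=\lfloor z+\sigma g\rfloor$ and $q_1=\prod_{p\in V}p^{\lceil2E^3/\log p\rceil}\le e^{E^4}$. If $a^ny\in R(E^5,Q)$, then $q_1a^ny\in U^Q(2E^3)$, so $q_1y\in U^Q(\hat z+\sigma\hat g+E^3)$. Apply \eqref{chain} to $q_1y$. Outside its exceptional event we get $a^ny\in U^Q(\sigma/L^2-E-E^5)$.
\end{proof}

Let $r_j=2^{2^j}$, with corresponding parameters $L_j,E_j$. Then $E_{j+1}^5\le E_j^{11}$. For large $j$, let $\xi_j$ be the random element $a^{\lfloor E_j^{15}g\rfloor}$ formed in rank $r_j$. Lemma~\ref{non} gives, for all $y\in X$ and $Q\le e^{E_j}$,
\begin{equation}\label{xi}
\PP\big(\xi_jy\in R(E_j^5,Q)\setminus R(E_{j+1}^5,Q)\big)\le2/L_j.
\end{equation}
Let $\mathcal Z_Q\subset\T$ be the set of rationals of denominator at most $Q$. We integrate \eqref{xi} and sum over all indices from $j$ on. For every $\Gamma$-invariant probability measure $\mu$ on $X$, this gives
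\begin{equation}\label{unif}
\mu\big(R(E_j^5,Q)\setminus\pi^{-1}\mathcal Z_Q\big)\le4/L_j\qquad(Q\le e^{E_j}).
\end{equation}

\section{Information of boxes}\label{S:info}

In Sections~\ref{S:info}--\ref{S:boot}, $\mu$ is a $\Gamma$-invariant probability measure on $X$. Let $\chi=e\circ\pi$, and let $\chi^*$ be its projection onto the $\Gamma$-invariant functions in $L^2(\mu)$. We assume that, for some $c>0$ and some complex $\alpha$ with $|\alpha|=1$,
\begin{equation}\label{bias}
\operatorname{Re}(\alpha\chi^*)\ge8c\quad\text{almost everywhere.}
\end{equation}
By the mean ergodic theorem, there is a random element $\zeta_*$ of $\Gamma$, taking finitely many values, with $\|\EE\chi(\zeta_*\,\cdot)-\chi^*\|_2\le c/20$. Fix a large $j_0$ with $4/L_{j_0}\le c/10$. Put $\eta=\exp(-E_{j_0}^5)$, and take $k,c'$ from Lemma~\ref{sums}.

We now let $r=r_{j_1}$ with $j_1\to\infty$, and put $\zeta_0=\zeta_*\xi_{j_0}\cdots\xi_{j_1-1}$, with independent factors. Then $\zeta_0=a^n$ with $n\in\Z^r$, and $|\hat n|\le E^{17}$ with probability $1-o(1)$.

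Give $\Omega=X\times[0,1)^r$ the product of $\mu$ and Lebesgue measure. The group $\R^r$ acts on $\Omega$, preserving this measure, by
\[
g\cdot(x,z)=\big(a^{\lfloor z+g\rfloor}x,\ z+g-\lfloor z+g\rfloor\big).
\]

\begin{defn}
The \emph{information} of a box $\tau$ at $(x,z)\in\Omega$ is $I(\tau)=-\log\mu(x+U(\tau+\hat z))$.
\end{defn}

It is non-negative and increasing in $\tau$. It is also \emph{stationary}: by \eqref{hat}, $I(\tau+\hat g)$ is $I(\tau)$ evaluated at $g\cdot(x,z)$. Call $\tau$ \emph{moderate} if $|\tau|\le e^{L^2}$ and $\omega(\tau)\ge1$. All error terms will be measured by
\[
w=E^2.
\]

We attach a partition $\mathcal P_\tau$ of $X$ to each box of positive size. Put $t_v=\omega_v\tau_v$. The quotient of $X$ by the image of $\{y\in B(\tau):y_\infty=0\}$ is $\R/D\Z$, where $D=\prod_{p\in V}p^{\lceil t_p/\log p\rceil}$. Divide this circle, starting at $0$, into $2^j$ equal arcs of length in $(e^{-t_\infty}/2,e^{-t_\infty}]$. The cells of $\mathcal P_\tau$ are the preimages of these arcs. The set $x+U(\tau)$ contains the cell $\mathcal P_\tau(x)$, and lies in the union of this cell and the two nearest cells on each side.

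\begin{lem}\label{sub}
Outside an event of probability $e^{-E}$, the following hold whenever $\tau$, $\tau'$ and $\tau\wedge\tau'$ are moderate:
\begin{gather}
I(\tau)\le-\log\mu(\mathcal P_{\tau+\hat z}(x))\le I(\tau)+w,\qquad I(\tau)\le\omega(\tau)+w,\label{cell}\\
I(\tau\vee\tau')+I(\tau\wedge\tau')\le I(\tau)+I(\tau')+w.\label{submod}
\end{gather}
\end{lem}
\begin{proof}
Write $I_{\mathcal A}=-\log\mu(\mathcal A(x))$ for a finite partition $\mathcal A$. We use three facts, valid for $t>0$.
\begin{enumerate}
\item[(i)] If each cell of $\mathcal A$ meets at most $C$ cells of $\mathcal B$, then $I_{\mathcal A\vee\mathcal B}\le I_{\mathcal A}+t$ outside measure $Ce^{-t}$.
\item[(ii)] Suppose a symmetric relation joins each cell to at most $C$ cells. Outside measure $Ce^{-t}$, the cells joined to $\mathcal A(x)$ have total measure at most $e^t\mu(\mathcal A(x))$.
\item[(iii)] $I_{\mathcal A\vee\mathcal B\vee\mathcal C}+I_{\mathcal C}-I_{\mathcal A\vee\mathcal C}-I_{\mathcal B\vee\mathcal C}\le t$ outside measure $e^{-t}$.
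\end{enumerate}
The first two follow by summing over the exceptional cells. The third holds because the exponential of its left side has mean at most $1$.

Fix $z$. Moderate boxes give at most $e^E$ different partitions, so we may apply these facts to all of them at once with $t=w/10$. Fact (ii) gives the first part of \eqref{cell}. Fact (i) gives the second, since $\mathcal P_{\tau+\hat z}$ has at most $e^{\omega(\tau)+E}$ cells. For \eqref{submod}, let $\mathcal A,\mathcal B,\mathcal C$ correspond to $\tau,\tau',\tau\wedge\tau'$. By \eqref{prod}, $I(\tau\vee\tau')\le I_{\mathcal A\vee\mathcal B}$. Each cell of $\mathcal A$ or $\mathcal B$ meets at most five cells of $\mathcal C$. Now combine (i), (ii) and (iii).
\end{proof}

\section{Regularity of scales}

For a bounded function $\varphi$ on $\Omega$, put $P_\sigma\varphi(o)=\EE\varphi(\sigma g\cdot o)$ and
\[
\mathcal E_\sigma(\varphi)=\langle\varphi,\varphi-P_\sigma\varphi\rangle=\tfrac12\EE|\varphi(\sigma g\cdot o)-\varphi(o)|^2.
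\]
By the spectral theorem, $P_\sigma=e^{-\sigma^2\mathcal D}$ for a non-negative self-adjoint operator $\mathcal D$.

\begin{lem}\label{max}
For bounded $\varphi$, measurable $A\subset\Omega$ and $t,b>0$:
\begin{enumerate}
\item[(a)] $\|\sup_\sigma|P_\sigma\varphi|\|_2\le2\|\varphi\|_2$;
\item[(b)] $\PP(A\cap\{\inf_\sigma P_\sigma1_A<t\})\le4t$;
\item[(c)] $\|\sup_{\sigma\le b}|P_\sigma\varphi-\varphi|\|_2^2\le16\,\mathcal E_b(\varphi)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use Rota's argument \cite{Ro}. By continuity in $\sigma>0$, it suffices to consider finitely many $\sigma$. If $W$ is a Brownian motion in $\R^r$, the process $W_u\cdot o$ is stationary and reversible. So $m_u=(P_{\sqrt u}\varphi)(W_u\cdot o)$ is the conditional expectation of $\varphi(o)$ given the process from time $u$ on. This is a reverse martingale, and $\EE(m_u\mid o)=P_{\sqrt{2u}}\varphi(o)$. Doob's inequality gives (a).

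For $\varphi=1_A$, optional stopping gives $\PP(o\in A,\ \inf m_u<2t)\le2t$. If $P_{\sqrt{2u}}1_A(o)<t$, then $m_u<2t$ with conditional probability at least $1/2$. This proves (b).

For (c), write $\varphi=\varphi_1+\varphi_2$ with $\varphi_1=P_b\varphi$. Then $\|\varphi_2\|_2^2\le\mathcal E_b(\varphi)$, and (a) applies to $\varphi_2$. The supremum for $\varphi_1$ is at most $\int_0^{b^2}|\mathcal De^{-u\mathcal D}\varphi_1|\,du$. Its norm is at most $\|\varphi_2\|_2$, because $xe^{-x}\le1-e^{-x}$.
\end{proof}

Define
\[
\varphi_0(x,z)=\operatorname{Re}\big(\alpha\,\EE\chi(\zeta_0x)\big),\qquad G=\{P_\sigma\varphi_0\ge7c\text{ for all }\sigma>0\}.
\]
The function $\varphi_0$ is within $c/20$ in $L^2$ of the invariant function $\operatorname{Re}(\alpha\chi^*)$. By \eqref{bias} and Lemma~\ref{max}(a), $\PP(G)\ge0.99$.

Until the end of Section~\ref{S:boot}, fix $s$ and $\lambda$ with
\begin{equation}\label{range}
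E^{20}\le s\le\exp(L^{1.1}),\qquad E^{21}\le\lambda\le E^{22},
\end{equation}
and let $\mathcal L=\{I(s)\le\lambda\}\subset\Omega$. Let $\mathcal S$ be the set of scales $b=2^jL^{210}s$, with $j\ge0$, that do not exceed $r^{1/10}s$. There are fewer than $L$ of them. Put
\[
\delta=L^{-1/10},\qquad M=\lceil L^{200}\rceil,\qquad\sigma_b=\frac b{ML^5}.
\]

\begin{defn}
A point of $\Omega$ is \emph{$b$-good} if $P_{\sigma_b}1_{\mathcal L}\ge\delta$ and $P_{\sigma_b}\varphi_0\ge4c$ there. The scale $b$ is \emph{regular} at $o$ if, for every $0\le\sigma\le10b$, the point $\sigma g\cdot o$ is $b$-good with probability at least $1-\delta/10$.
\end{defn}

\begin{lem}\label{reg}
Outside an event of probability $9\delta$, every point of $\mathcal L\cap G$ has at most $L^{0.7}$ irregular scales in $\mathcal S$.
\end{lem}
\begin{proof}
By Lemma~\ref{max}(b), we may restrict to points with $\inf_\sigma P_\sigma1_{\mathcal L}\ge2\delta$, at a cost of $8\delta$. Let $\psi_b$ be a $[0,1]$-valued, $O(1/\delta)$-Lipschitz function of the pair $(P_{\sigma_b}1_{\mathcal L},P_{\sigma_b}\varphi_0)$. Choose it to equal $1$ at points that are not $b$-good, and $0$ when the two entries are at least $2\delta$ and $7c$.

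If $b$ is irregular at one of the remaining points, then $\sup_{\sigma\le10b}|P_\sigma\psi_b-\psi_b|>\delta/10$ there. By Lemma~\ref{max}(c), this has probability
\[
O(\delta^{-4})\big(\mathcal E_{10b}(P_{\sigma_b}1_{\mathcal L})+\mathcal E_{10b}(P_{\sigma_b}\varphi_0)\big).
\]
Uniformly in $x\ge0$, we have $\sum_{b\in\mathcal S}e^{-2\sigma_b^2x}(1-e^{-100b^2x})=O(\log L)$. So these probabilities sum to $O(L^{0.4}\log L)$, and Markov's inequality finishes the proof.
\end{proof}

\section{Main bootstrapping lemma}\label{S:boot}

Put $\Lambda_0=\lambda\exp(L^{3/4})$. This section proves the following.

\begin{lem}[Bootstrap lemma]\label{boot}
Outside an event of probability $10\delta$, every point of $G$ with $I(s)\le\lambda$ satisfies $I(r^{1/20}s)\le\Lambda_0$.
\end{lem}

Write $H(\tau)=I(s+\tau)$, and call a vector $g$ \emph{low} if $H(\hat g)\le\lambda$, that is, if $g\cdot o\in\mathcal L$. Pointwise statements are made outside the exceptional event of Lemma~\ref{sub}. That event, and Gaussian vectors that are not tame, contribute $o(1)$ to the expectations below.

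The boxes we use have coordinates at most $\exp(2L^{1.1})$ in absolute value. So $H$ satisfies \eqref{submod} whenever $\omega(\tau\wedge\tau')\ge-0.9s$. In particular, for $0\le\tau\le\kappa$,
\begin{equation}\label{dim}
H(\kappa\vee\gamma)-H(\kappa)\le H(\tau\vee\gamma)-H(\tau)+w.
\end{equation}

We discard information carried by places of small total weight by setting
\[
J(\tau)=\min\Big\{\Lambda_0,\ \inf_{\tau'\le\tau}\Big(H(\tau')+\frac{10\Lambda_0}s\,\omega(\tau-\tau')\Big)\Big\}.
\]
This is the usual convolution of a submodular function with a linear one \cite{Ed}. The function $J$ is stationary and increasing, $0\le J\le H$, and
\[
|J(\tau)-J(\tau')|\le10\Lambda_0\,\omega(|\tau-\tau'|)/s.
\]
Suppose that a box $\tau$ depends on $(g,h)$ in such a way that each $\tau_v$ is an $r^{1/9}s$-Lipschitz function of $(\hat g_v,\hat h_v)$. Then \eqref{hat} and Poincar\'e's inequality give, at every point of $\Omega$,
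\begin{equation}\label{var}
\operatorname{Var}_{g,h}J(\tau)=O(\Lambda_0^2r^{-7/9})\le\lambda^2r^{-3/4}.
\end{equation}

\begin{lem}\label{J}
\begin{enumerate}
\item[(a)] $J$ satisfies \eqref{submod} when $\omega(\tau\wedge\tau')\ge-s/2$, and hence satisfies \eqref{dim}.
\item[(b)] If $g_1,\dots,g_m$ are low, $\kappa=\hat g_1\vee\dots\vee\hat g_m$ and $J(\kappa)<\Lambda_0$, then $H(\kappa)\le J(\kappa)+m(\lambda+w)$.
\item[(c)] If $b\in\mathcal S$ is regular, there are at most $L^2$ low vectors whose maximum $\kappa$ satisfies $2b/L^3\le\kappa\le b$.
\item[(d)] For $0\le b\le r^{1/10}s$ and $1\le T\le L^{300}$, we have $J(T(b+s))\le5TL^3(J(b)+\lambda)$ outside an event of probability $r^{-1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) If $J(\tau)$ or $J(\tau')$ equals $\Lambda_0$, use monotonicity. Otherwise, near-minimizers $\tau_1\le\tau$ and $\tau_1'\le\tau'$ each lose size less than $s/10$. Apply \eqref{submod} to them, and use $\omega(\tau_1\vee\tau_1')+\omega(\tau_1\wedge\tau_1')=\omega(\tau_1)+\omega(\tau_1')$.

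(b) A near-minimizer $\tau'\le\kappa$ satisfies $\omega(\tau'\wedge\hat g_j)\ge-s/10$ for each $j$. So adjoining the boxes $\hat g_j$ to $\tau'$ one at a time increases $H$ by at most $\lambda+w$ each time.

(c) Consider $g^*=\frac b{2L}g+\sigma_bg'$, and fix $v$. With probability at least $1/3$, the vector $g$ is tame, $\frac b{2L}g\cdot o$ is $b$-good, and $\hat g_v\ge6/L^2$. Hence, with probability at least $\delta/6$, the vector $g^*$ is low, $\hat g^*\le b$, and $\hat g^*_v\ge2b/L^3$. Since $|V|(1-\delta/6)^{\lfloor L^2\rfloor}<1$, some $\lfloor L^2\rfloor$ samples include such a vector for every $v$.

(d) Write $g$ as $(g_1-g_2)/\sqrt2$ with independent Gaussians. Stationarity and \eqref{var} give
\[
\EE|J(b+\sigma\hat g)-J(b)|^2\le2\lambda^2r^{-3/4}\qquad(\sigma\le r^{1/9}s).
\]
Take $\lfloor L^2\rfloor$ independent Gaussians $g$, and consider all the boxes $b+j\frac{b+s}{2L}\hat g$ with $0\le j\le\lceil2TL\rceil$. Outside joint probability $r^{-1/2}$, all the Gaussians are tame, each box has $J\le J(b)+\lambda$, and the maximum of the boxes is at least $T(b+s)$. The minimum of two consecutive boxes has size at least $-s/2$. Adjoin them one at a time using (a).
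\end{proof}

We now describe the layers. Fix $b\in\mathcal S$ and put $b_0=b/L^3$. For $\theta\in[1,2]$ and $g\in\R^r$, let
\[
u=\theta bg/M,\qquad\tau_i=\theta b_0\vee i\hat u.
\]
These boxes increase with $i$. For fixed $1\le i<3M$, a set $A\subset V$ and $j\in\{1,3\}$, write
\[
[A]_j=\tau_i+(\tau_{i+j}-\tau_i)1_A,\qquad H_j(A)=H([A]_j)-H(\tau_i).
\]
The next lemma says that near a good position a layer cannot have $k$ nearly independent pieces that all carry information.

\begin{lem}\label{layer}
Fix $\theta$, $i$, a tame $g$, and a partition $\mathcal A$ of $V$ into $2k+3$ possibly empty sets. Suppose that $k$ of them, $A_1,\dots,A_k$, satisfy $\omega(A_l)\le L^{-9}$. Outside an event of probability $2e^{-E}$, there is no $f\ge\lambda$ for which all of the following hold:
\begin{enumerate}
\item[(1)] $(i+2)u\cdot o$ is $b$-good;
\item[(2)] $H_1(A_l)\ge f$ for $1\le l\le k$;
\item[(3)] $\sum_{A\in\mathcal A}H_3(A)\le H_3(V)+c'f/20$.
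\end{enumerate}
\end{lem}
\begin{proof}
Fix $z$, and put $\beta_j=s+\hat z+\tau_{i+j}$. Choose a point $x_C$ in each cell $C$ of $\mathcal P_{\beta_0}$. For $x\in C$, let $y\in B(\beta_0)$ be the lift of $x-x_C$. By \eqref{prod}, this lift is unique, and the lifts coming from two points of $C$ differ by an element of $B(\beta_0)$.

Let $Z_A$ record the components $y_v$, $v\in A$, to precision $\beta_3$. At a prime this means the coset of the corresponding factor of $B(\beta_3)$. At $\infty$ it means the dyadic interval containing $y_\infty$ whose length lies in $(e^{-t}/2,e^{-t}]$, where $t=\omega_\infty\beta_{3,\infty}$. Define $Z_A'$ in the same way with precision $\beta_1$; it is a function of $Z_A$. Call two values of $Z_A$ neighbours if the corresponding values of $Z'_A$ agree at the primes and are at most two intervals apart at $\infty$.

The cell of the partition by $(C,Z_A)$ containing $x$ lies in $x+U(s+\hat z+[A]_3)$. Conversely, by \eqref{prod}, each cell of $\mathcal P_{s+\hat z+[A]_3}$ meets $O(1)$ cells of that partition. The same holds for $Z'_A$ and $[A]_1$. We apply \eqref{cell} and facts (i), (ii) from the proof of Lemma~\ref{sub}. Outside probability $e^{-E}+O(e^{-w})$, for $A\in\mathcal A\cup\{V\}$, we obtain
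\begin{equation}\label{dict}
-\log\mu(Z_A\mid C)=H_3(A)+O(w),\qquad-\log\mu(\text{neighbours of }Z_A\mid C)=H_1(A)+O(w).
\end{equation}

For each value of $Z_A$ in $C$, choose a lift $y$ giving that value. Let $y_A$ be the adele equal to this lift on $A$ and to $0$ elsewhere. Put
\[
\zeta=a^{\lfloor z+(i+2)u+\sigma_bg'\rfloor}\zeta_0=a^n,\qquad m=b_0/(4M).
\]
From the definition of the $\tau_j$, we have $\tau_{i+3}\ge(i+2)\hat u+m$ everywhere, and $(i+2)\hat u\ge\tau_{i+1}+m$ wherever $\tau_{i+1}>\tau_i$. Moreover $L\sigma_b+s+E^{17}=o(m)$. So, with probability $1-o(1)$,
\begin{equation}\label{margin}
\hat n+m/2\le\beta_3\ \text{ everywhere},\qquad\hat n\ge\beta_1\ \text{ wherever }\beta_1>\beta_0.
\end{equation}
Since $y-\sum_Ay_A\in B(\beta_3)$, the first inequality gives $\pi(\zeta x)=\pi(\zeta x_C)+\sum_A\pi(\zeta y_A)+o(1)$. Therefore (1) implies
\begin{equation}\label{biased}
\operatorname{Re}\Big(\alpha\,\EE_\zeta\,e\big(\pi(\zeta x_C)+\textstyle\sum_A\pi(\zeta y_A)\big)\Big)\ge3c.
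\end{equation}

We check the hypothesis of Lemma~\ref{sums}. Let $y^*\in B(\beta_0)$ be the difference of two of the adeles $y_{A_l}$, and put $b'=\sigma_b/(2L^2)$. Apply \eqref{xi} and Lemma~\ref{non} with $Q=1$ to the successive independent factors of $\zeta$, conditioning each time on the others. Outside probability $4/L_{j_0}+o(1)\le c/8$, the inequalities \eqref{margin} hold, and $\|\pi(\zeta y^*)\|\le\eta$ implies that $y^*$ is congruent modulo $\Q$ to an element of $B(\hat n+b')$.

Suppose that this congruence holds. Since $y^*$ is supported on $A_l$, it lies in $B(\beta)$, where $\beta$ equals $\beta_0$ on $A_l$ and $\hat n+b'$ elsewhere. Also $\hat n+b'\le\beta_3\le\beta_0+6Lb/M$, so
\[
\omega\big(\beta\wedge(\hat n+b')\big)\ge\frac b{2ML^7}-\frac{6Lb}M\,\omega(A_l)>1.
\]
By \eqref{prod} and \eqref{margin}, $y^*\in B(\hat n+b')\cap B(\beta_0)\subset B(\beta_1)$. So the two values are neighbours, as required.

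Now suppose that (1)--(3) and \eqref{dict} hold, and take a power of two $f'\in(f/4,f/2]$. The values $Z_{A_1},\dots,Z_{A_k}$ are rare at level $f'$, they satisfy \eqref{biased}, and
\[
\mu(Z_V\mid C)\le e^{c'f'/2}\prod_{A\in\mathcal A}\mu(Z_A\mid C).
\]
By Lemma~\ref{sums}, applied to the product of the conditional laws, such values have total conditional probability at most $e^{-c'f'/2}$. Sum over powers of two $f'\ge\lambda/4$.
\end{proof}

The independence in (3) will come from stationarity. Given $\Lambda\le\Lambda_0$, let $\bar H=\min(H,\Lambda)$. Since $H$ is increasing, $\bar H$ also satisfies \eqref{submod}. For $q\in\R^r$, define
\[
D_q(\tau)=\bar H(\tau+\hat q_+)+\bar H(\tau+\hat q_-)-\bar H(\tau+|\hat q|)-\bar H(\tau).
\]
This measures the information shared by the places where $\hat q>0$ and those where $\hat q<0$. On average it is of second order.

\begin{lem}\label{defect}
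If $\tau\ge0$ and $|\hat q|\le\varepsilon\tau$, where $0<\varepsilon\le1/2$, then
\[
\int_1^2\EE\,D_q(\theta\tau)_+\,d\theta\le2\varepsilon^2\Lambda+O(w).
\]
\end{lem}
\begin{proof}
For $\kappa\ge0$, let $\Psi(\kappa)=\EE\bar H(\kappa)$ and $\Phi(\kappa)=\Psi(\kappa+\hat q_+)-\Psi(\kappa)\ge0$. By submodularity, enlarging $\kappa$ where $\hat q\le0$ increases $\Phi$ by at most $O(w)$. By stationarity we also have $\Phi(\kappa)=\Psi(\kappa+\hat q_-)-\Psi(\kappa)$, so the same is true of enlarging $\kappa$ where $\hat q>0$. Hence $\Phi(\kappa')\le\Phi(\kappa)+O(w)$ whenever $\kappa'\ge\kappa$. It follows that
\[
\EE D_q(\theta\tau)=\Phi(\theta\tau)-\Phi(\theta\tau+\hat q_-)\le\Phi(\theta\tau)-\Phi((\theta+\varepsilon)\tau)+O(w).
\]
The integral of this over $[1,2]$ is at most $\varepsilon\Phi(\tau)+O(w)$. In turn,
\[
\Phi(\tau)\le2\int_{1/2}^1\Phi(\theta\tau)\,d\theta+O(w)\le2\int_{1/2}^1\big(\Psi((\theta+\varepsilon)\tau)-\Psi(\theta\tau)\big)\,d\theta+O(w)\le2\varepsilon\Lambda+O(w).
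\]
Finally $D_q\ge-w$ by submodularity, so taking the positive part costs $O(w)$.
\end{proof}

We combine the last two lemmas to show that $J$ hardly grows at a regular scale.

\begin{lem}\label{slow}
Let $b\in\mathcal S$ and $L^{250}\lambda\le\Lambda\le\Lambda_0$. Let $\mathcal R$ be the event that $b$ is regular and $J(6Lb)\le\Lambda/2$. Then
\[
\PP\big(\mathcal R\cap\{J(2b)-J(b)>\Lambda L^{-10}\}\big)\le L^{-10}.
\]
\end{lem}
\begin{proof}
Put $N=L^{40}$ and $K=L^{51}$. For real $m$ let $h_m=\frac bM(Kh-mg)$. Give each place the slope $\rho_v=K\hat h_v/\hat g_v$ if $\hat g_v>0$, and $\rho_v=-\infty$ otherwise. Where $\hat g>0$, we have
\begin{equation}\label{slope}
\hat h_m=(\rho-m)\hat u/\theta.
\end{equation}
In the first three steps, a point of $\mathcal R$ and $\theta\in[1,2]$ are fixed.

\medskip\noindent\emph{Step 1: distributing the growth among layers and slopes.} Put
\[
\tau_i^*=b\vee i\hat u,\qquad d_i=\EE_g\big(J(\tau^*_{i+1})-J(\tau^*_i)\big).
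\]
For tame $g$ we have $\tau_1^*=b$. The maximum of $\lfloor L^2\rfloor$ independent copies of $\tau_{3M}^*=b\vee3\theta b\hat g$ is at least $2b$ with probability $1-o(1)$. By \eqref{dim} for $J$,
\begin{equation}\label{sumd}
\sum_{1\le i<3M}d_i\ge\frac{J(2b)-J(b)}{2L^2}-O(w).
\end{equation}

Fix $i$. For $1\le l\le k$, define
\[
\gamma_l=(i+1)\hat u\ \wedge\ \big(i\hat u+\hat h_{lN+N/3}\big)\ \wedge\ \big(i\hat u-\hat h_{lN+2N/3}\big).
\]
By \eqref{slope}, $\gamma_l$ exceeds $i\hat u$ only at places with slope in $(lN+N/3,\,lN+2N/3)$. It equals $(i+1)\hat u$ when the slope lies in this interval at distance at least $2$ from its ends.

Let $g$ be tame. A place where $\tau^*_{i+1}>\tau_i^*$ has $1/6\le\hat g_v\le L$. So $\gamma_l=(i+1)\hat u$ at that place with probability at least $L^{-11}/100$ over $h$. Consequently, with probability $1-o(1)$, the maximum of $\tau_i^*$ and $\lfloor L^{13}\rfloor$ copies of $\gamma_l$ with independent $h$ equals $\tau^*_{i+1}$. Using \eqref{dim} again,
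\[
\EE_{g,h}\big(J(\tau_i^*\vee\gamma_l)-J(\tau_i^*)\big)\ge d_iL^{-14}-O(w).
\]
The coordinates of both boxes are $10b$-Lipschitz in $(\hat g_v,\hat h_v)$. By \eqref{var}, with probability $1-O(r^{-3/4})$,
\begin{equation}\label{richJ}
J(\tau_i^*\vee\gamma_l)-J(\tau_i^*)\ge d_iL^{-14}-3\lambda\qquad(1\le l\le k).
\end{equation}

\medskip\noindent\emph{Step 2: passing from $J$ to $H$.} Call $(g,h)$ \emph{suitable} for $i$ if both vectors are tame, \eqref{richJ} holds, $iu$ is low, $(i+2)u\cdot o$ is $b$-good, and
\[
\omega\{v:0\le\rho_v\le(k+2)N\}\le L^{-9}.
\]
By regularity, $iu$ is low with probability at least $(1-\delta/10)\delta$, since it has an independent Gaussian summand of scale $\sigma_b$. Also by regularity, $(i+2)u\cdot o$ fails to be good with probability at most $\delta/10$. For tame $g$, the displayed weight has mean $O(L^{-10})$ over $h$. So $(g,h)$ is suitable with probability at least $\delta/2$.

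Let $(g,h)$ be suitable. Take $\kappa$ from Lemma~\ref{J}(c), and put $\kappa'=\kappa\vee i\hat u$. Then $\tau_i\le\kappa'\le\tau_i^*\le6Lb$. By Lemma~\ref{J}(b), $H(\kappa')\le J(\kappa')+2L^2\lambda$. In particular $H(\tau_i)\le3\Lambda/4$. Applying \eqref{dim} first to $H$ and then to $J$, we get
\begin{equation}\label{rich}
\begin{split}
H(\tau_i\vee\gamma_l)-H(\tau_i)&\ge H(\kappa'\vee\gamma_l)-H(\kappa')-w\\
&\ge J(\kappa'\vee\gamma_l)-J(\kappa')-2L^2\lambda-w\\
&\ge f_i:=d_iL^{-14}-3L^2\lambda.
\end{split}
\end{equation}
The number $f_i$ does not depend on $(g,h)$. Since $d_i\le\Lambda/2+1$, we have $f_i\le\Lambda/4$.

\medskip\noindent\emph{Step 3: splitting the layer.} For tame $g,h$, put $F_i(A)=\bar H([A]_3)-\bar H(\tau_i)$ and
\[
Y_i=\frac{F_i(V)}N+\sum_{m\in\Z\cap[0,(k+2)N]}D_{h_m}(\tau_i)_++Nw.
\]
Suppose that $\rho\ge m+6$ on $A$ and $\rho\le m-6$ on $A'$. By \eqref{slope}, the layer $\tau_{i+3}-\tau_i\le3\hat u_+$ is at most $(\hat h_m)_+$ on $A$ and at most $(\hat h_m)_-$ on $A'$. Two applications of submodularity give
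\begin{equation}\label{split}
F_i(A)+F_i(A')\le F_i(A\cup A')+D_{h_m}(\tau_i)+2w.
\end{equation}

Apply this repeatedly to the strips $\{30j\le\rho<30j+15\}$ with slopes in $[0,(k+2)N]$. The sum of $F_i$ over these strips is $O(NY_i)$. So for each $1\le l\le k+1$ there is a strip $S_l$, with slopes in $[lN,lN+N/4]$, such that $F_i(S_l)=O(Y_i)$.

These $k+1$ strips cut the rest of $V$ into sets $A_0,\dots,A_{k+1}$, in order of increasing slope. Let $\mathcal A$ consist of the $A_l$ and the $S_l$. Applying \eqref{split} across each $S_l$, we obtain
\begin{equation}\label{total}
\sum_{A\in\mathcal A}F_i(A)\le F_i(V)+C_1Y_i
\end{equation}
for a constant $C_1$.

Now suppose that $(g,h)$ is suitable and $f_i>\lambda+20C_1Y_i/c'$. For $1\le l\le k$ we have $[A_l]_1\ge\tau_i\vee\gamma_l$, so \eqref{rich} gives $H_1(A_l)\ge f_i$ and $F_i(A_l)\ge f_i$. Since $k\ge2$, inequality \eqref{total} forces $F_i(A)<F_i(V)$ for every $A\in\mathcal A$. Thus no truncation occurs in $F_i(A)$, and $F_i(A)=H_3(A)$. Also $F_i(V)\le H_3(V)$. All three conditions of Lemma~\ref{layer} therefore hold with $f=f_i$.

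For fixed $\theta,i,g,h$ there are at most $N^{k+1}$ possible partitions $\mathcal A$. Hence, outside a subset of $\Omega$ of probability $2N^{k+1}e^{-E}$, suitability implies
\begin{equation}\label{key}
f_i\le\lambda+O(Y_i).
\end{equation}

\medskip\noindent\emph{Step 4: averaging.} Set $Y_i=0$ unless $g,h$ are tame. Average over $\Omega$, $\theta$, $g$ and $h$. By Step 2 and \eqref{key},
\[
\tfrac\delta2\,\EE\big(1_{\mathcal R}(f_i)_+\big)\le2\lambda+O(\EE Y_i).
\]
The sum $\sum_iF_i(V)$ telescopes and is at most $3\Lambda$. For tame $g,h$, Lemma~\ref{defect} applies with $\tau=b_0\vee(ib/M)\hat g$, $q=h_m$ and $\varepsilon=2KL^4/M$. Therefore
\[
\sum_i\EE Y_i\le\frac{3\Lambda}N+O\big(MN(\varepsilon^2\Lambda+w)\big)=O(\Lambda L^{-40}).
\]
Together with \eqref{sumd} and the definition of $f_i$, this gives
\[
\EE\big(1_{\mathcal R}(J(2b)-J(b))\big)=O\big(L^{17}(ML^2\lambda+\Lambda L^{-40})\big)\le\Lambda L^{-21}.
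\]
The lemma follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{boot}]
Discard the exceptional events of the following lemmas:
\begin{itemize}
\item Lemma~\ref{reg};
\item Lemma~\ref{J}(d), for $b=0$ and $T=L^{210}$, and for every $b\in\mathcal S$ and $T=6L$;
\item Lemma~\ref{slow}, for every $b\in\mathcal S$ and every power of two $\Lambda\in[L^{250}\lambda,\Lambda_0]$.
\end{itemize}
Their total probability is at most $10\delta$.

Take a remaining point of $\mathcal L\cap G$, and put $J^+(b)=\max(J(b),L^{250}\lambda)$. Since $J(0)\le\lambda$, Lemma~\ref{J}(d) gives $J^+(b)=L^{250}\lambda$ at the smallest scale of $\mathcal S$. At every scale it gives $J(6Lb)\le L^5J^+(b)$, and hence $J^+(2b)\le L^5J^+(b)$.

Suppose that $b$ is regular and $J^+(b)\le\Lambda_0/L^6$. Apply Lemma~\ref{slow} with $\Lambda$ between $2L^5J^+(b)$ and $4L^5J^+(b)$. We get $J^+(2b)\le(1+4L^{-5})J^+(b)$. There are at most $L^{0.7}$ irregular scales, so by induction
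\[
J^+(b)\le2L^{250+5L^{0.7}}\lambda\le\Lambda_0/L^6\qquad(b\in\mathcal S).
\]

The largest regular scale $b$ satisfies $2b/L^3\ge r^{1/20}s$. With $\kappa$ from Lemma~\ref{J}(c), Lemma~\ref{J}(b) gives
\[
I(r^{1/20}s)\le H(\kappa)\le J(b)+2L^2\lambda\le\Lambda_0.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{decomp}}

Every $\Sigma$-invariant probability measure on $\T$ has a $\Gamma$-invariant lift to $X$. Indeed, its lifts form a non-empty compact convex set on which $\Sigma$ acts. The Markov--Kakutani theorem provides a fixed point, and $\Sigma$ acts invertibly on $X$.

\begin{proof}[Proof of Theorem~\ref{main}]
The atomic and non-atomic parts of an invariant measure are invariant, because the maps $T_a$ are finite-to-one. The mass of an atom does not decrease under $T_a$, so every atom has a finite orbit and is rational. It remains to consider a non-atomic invariant probability measure.

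Suppose that it is not Lebesgue measure. After applying some $T_m$, we may assume that its first Fourier coefficient is non-zero. Let $\mu$ be an invariant lift to $X$. Then $\chi^*\neq0$. After conditioning $\mu$ on an invariant set, we may assume that \eqref{bias} holds. The measure $\pi_*\mu$ is still non-atomic.

By \eqref{cell}, $I(E^{20})\le E^{21}$ with probability $1-o(1)$. Starting from this, apply Lemma~\ref{boot} $\lfloor L^{1/11}\rfloor$ times. The parameters remain in the range \eqref{range}, and the exceptional probabilities sum to at most $10L^{1/11-1/10}=o(1)$. Since $\PP(G)\ge0.99$, we obtain a number $n$ with
\[
\log n\ge L^{12/11}/21,\qquad\PP\big(I(n)\le E^{22}\big)\ge1/2.
\]
Let $U=\{y\in X:\|\pi(y)\|\le e^{-n/(2E)}\}$. It contains $U(n+\hat z)$ for every $z\in[0,1)^r$. So the set of $x$ with $\mu(x+U)\ge\exp(-E^{22})$ has measure at least $1/2$.

Fix such an $x$, and put $r'=\lceil2E^{22}\rceil$. Let $a$ run through the $2^{r'}$ products of subsets of $\{a_1,\dots,a_{r'}\}$. Each set $a(x+U)$ has measure greater than $2^{-r'}$, so two of them intersect. Clearing denominators, we find an integer $q$ with
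\[
1\le q\le Q:=\prod_{i\le r'}\hgt(a_i),\qquad\|q\pi(x)\|\le2Qe^{-n/(2E)}.
\]
By Lemma~\ref{gens}, $\log Q\le\exp(O(L^{1.0816}))$. Since $1.0816<12/11$, both $\log Q$ and $E$ are $n^{o(1)}$. Hence $\mu(R(\sqrt n,Q))\ge1/2$.

Choose $j$ with $E_j^5\le\sqrt n<E_{j+1}^5$. Then $E_j\ge n^{1/22}\ge\log Q$. Since $\pi_*\mu$ has no atoms, \eqref{unif} gives $1/2\le4/L_j$. This is false for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decomp}]
Let $\nu$ be an invariant probability measure on $\T$. Since $\mathcal Z_Q\subset T_a^{-1}\mathcal Z_Q$, the restriction $\nu^Q$ of $\nu$ to $\T\setminus\mathcal Z_Q$ is invariant. Consider any weak limit of such restrictions, with $\nu$ varying and $Q\to\infty$. By \eqref{unif} it has no rational atoms, so by Theorem~\ref{main} it is a multiple of Lebesgue measure. We can therefore fix $Q$ such that $|\widehat{\nu^Q}(n)|\le\varepsilon/3$ for all invariant $\nu$ and all $0<|n|\le1/\varepsilon$.

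By \eqref{unif}, after decreasing $\eta$ we may assume that every $\nu^Q$ gives mass at most $\varepsilon/3$ to the $\eta$-neighbourhood of $\mathcal Z_Q$. Take a continuous function $\psi:\T\to[0,1]$ that is supported in this neighbourhood and equals $1$ on $\mathcal Z_Q$. For every invariant $\nu$, the Fourier coefficients of $(1-\psi)\nu$ in the given range are then at most $2\varepsilon/3$ in absolute value.

Put $\mu_1=(1-\psi)(\nu_{S_j}*\mu)$ and $\mu_2=\psi\,(\nu_{S_j}*\mu)$. Every weak limit of $\nu_{S_j}*\mu$ as $j\to\infty$ is invariant, even when $\mu$ varies with $j$. So the required bound on $\widehat{\mu_1}$ holds for all large $j$, uniformly in $\mu$.
\end{proof}

\end{document}
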